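# Communication complexity of approximate market equilibria

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that finding an $\epsilon$-approximate competitive equilibrium of a market with $n$ buyers, $m$ divisible goods and concave utilities requires $(1/\epsilon)^{\Omega(\min\{n,m\})}$ bits of randomized communication. This holds for all $n,m\ge16$ and all $\epsilon$ below an absolute constant, even in Fisher markets with equal budgets. For $n\ge m$ a deterministic protocol matches the bound, up to a factor $n$ and the constant in the exponent. For constant $\epsilon$ we also prove $\exp(n)$ lower bounds for finding an $\epsilon$-core allocation, and for finding an allocation that is both $\epsilon$-envy-free and $\epsilon$-efficient.

## 1 Introduction

A classical argument for markets, due to Hayek [Hay45], is that they coordinate dispersed private knowledge while transmitting very little of it. The cost of this coordination has been measured in three ways.

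- **Verification.** Once equilibrium prices and bundles are announced, each agent can check her own part. Under regularity assumptions, no mechanism verifies efficiency with a message space of smaller dimension [MR74, Hur77]; see the survey [Seg06].
- **Price adjustment.** No process that sees only prices and exact aggregate excess demands clears every market to within $\epsilon$ in $\mathsf{poly}(m,1/\epsilon)$ steps [PY10].
- **Computation.** Approximate Fisher equilibria are PPAD-hard to compute [CT09, VY11, DFHM24]. If buyers accept a small constant loss of utility, hardness follows from the PCP-for-PPAD conjecture [DFHM26], a proof of which was recently announced (see [PV26]).

These results leave open how much information must be exchanged in order to *find* an equilibrium. The first concerns an equilibrium that someone already knows. The second does not cover agents who report marginal rates, submit bids, or do anything else beyond stating a demand. The hard markets in the third have polynomial-size descriptions, which the agents could simply publish. To our knowledge, no superpolynomial communication lower bound was known for markets with divisible goods and concave utilities.

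We show that the answer is exponential.

**Theorem** (Main Theorem, informal). *For every sufficiently small $\epsilon>0$:*

**Equilibrium.** *With $n\ge 16$ buyers and $n$ goods, the communication complexity of $\epsilon$-equilibrium is $(1/\epsilon)^{\Theta(n)}$.*

**Allocations.** *Even when no prices are requested, $2^{\Omega(n)}$ bits are needed to find an $\epsilon$-core allocation, or an $\epsilon$-envy-free and $\epsilon$-efficient one.*

### 1.1 Decentralized adjustment processes

Tâtonnement may fail to converge [Sca60], and local price mechanisms that always converge need detailed information about the derivatives of demand [SS78]. One may still hope that some richer process is fast.

Call a process *decentralized* if in each round every buyer broadcasts a message that depends only on her own utility, the history, and random coins, and her final bundle depends only on the same data. An auctioneer without private information may also take part. We place no restriction on computation or incentives. Every such process is a communication protocol, so the Main Theorem gives the following.

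**Corollary 1.1** (Adjustment processes). *There is a constant $\epsilon>0$ such that every decentralized process with $\mathsf{poly}(n)$-bit messages needs, on some market with $n$ buyers and $n$ goods, $2^{\Omega(n)}$ rounds to produce an $\epsilon$-equilibrium.*

### 1.2 Techniques

Approximate equilibria always exist and have short certificates, so nondeterministic lower bounds cannot help. Babichenko and Rubinstein [BR16] overcame the same difficulty for Nash equilibria, and we follow their plan. They lift an end-of-line problem from queries to communication and embed it in a *locally computable* Brouwer function. They then let the equilibrium itself carry the short conversation that evaluates this function.

In a game, payoffs can be chosen freely, and one player can be paid to imitate another. A buyer sees only prices, and her demand must come from a concave utility. The main new step is to build an imitation gadget out of income effects. Assigning one consumer to each good is an idea from the Sonnenschein–Mantel–Debreu theorem [Deb74]. That theorem concerns exact optimizers. Our gadget tolerates a loss of utility that does not shrink with the dimension.

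To get the right dependence on $\epsilon$, we also need a hard Brouwer function at every accuracy. We give a short construction on two-sparse vectors. Its forward and backward flows come from [HPV89], and its use of a code in the normalized Euclidean norm comes from [Rub16].

### 1.3 Additional related literature

Roughgarden and Weinstein [RW16] introduced two-party fixed point problems. Ganor, Karthik and Pálvölgyi [GKP19] proved exponential lower bounds for the total versions at constant accuracy. Proposition 4.3 is a version of their result with a stronger Lipschitz condition and explicit dependence on the accuracy. Our use of Lipschitz extension follows these papers.

Deng, Papadimitriou and Safra [DPS03] gave a communication lower bound of polynomial size for market equilibrium. Nisan and Segal [NS06] gave exponential bounds for indivisible goods, where even verification is hard. Cole and Tao [CT19] raised the question of communication for efficient and envy-free lotteries. Tröbst and Vazirani [TV24] proved that such lotteries are PPAD-hard in matching markets, and we borrow their device of interpolating agents. Our argument for the core is a variant of core convergence [DS63, And78].

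## 2 Results and proof overview

In the lower bounds, Alice knows the utilities of some buyers and Bob knows the rest. At the end, each party only has to know the bundles of its own buyers. Protocols may use public coins and err with probability $1/3$. The bounds therefore also hold when every buyer is a separate party. Definitions are in Section 3.

**Theorem 2.1.** *There are constants $c,\epsilon_0>0$ such that for all $n,m\ge16$ and $\epsilon\le\epsilon_0$, finding a weak $\epsilon$-equilibrium with $n$ buyers and $m$ goods requires $(1/\epsilon)^{c\min\{n,m\}}$ bits.*

**Theorem 2.2.** *There is a constant $\epsilon>0$ such that, with $n$ buyers and $n$ goods, each of the following requires $2^{\Omega(n)}$ bits:*

1. *finding an allocation in the $\epsilon$-core;*
2. *finding an $\epsilon$-envy-free and $\epsilon$-efficient allocation.*

The next theorem shows that $\min\{n,m\}$ is the right parameter. It holds with every buyer a separate party.

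**Theorem 2.3.** *For $\epsilon\le1/2$, an $\epsilon$-equilibrium can be found deterministically with $n(1/\epsilon)^{O(m)}$ bits, and also with $\mathsf{poly}(m)(n/\epsilon)^{O(n)}$ bits.*

### 2.1 Overview of the proofs

**A line that neither party knows.** As in [BR16], Bob holds a label for each vertex. Alice holds a table that turns the label into the neighbors of that vertex on a long line.

**A fixed point.** We build a function $f$ on $[-1,1]^D$. Bob's coordinates read a position on the line and attach his labels. Alice's coordinates read a labeled position and move it. Approximate fixed points reveal the end of the line.

**A market.** Write the prices as $\mathbf 1+z$. Buyer $i$ must buy a large amount of good $i$, so the money she has left tracks $z_i$. She also makes a small trade $-\tau q$, priced like a quadratic scoring rule, so her best choice is $q\approx z$. Finally, her purchase of good $i$ changes by $\tau f_i(q)$ per capita. She is compensated for this change according to her remaining money, so it barely distorts her choice of $q$. Excess demand is then about $\tau(f(z)-z)$, although buyer $i$ knows only $f_i$.

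**Removing prices.** In an enlarged market, core allocations and fair efficient allocations are approximately supported by prices. These prices can be read off the buyers' utility levels.

## 3 Preliminaries

**Notation.** On $\mathbb R^d$ we use the *normalized* inner product $\langle x,y\rangle=\frac1d\sum_jx_jy_j$ and its norm $\|\cdot\|$. The ordinary $\ell_1$ norm is $|\cdot|_1$, and $t_+=\max\{t,0\}$. We write $\mathsf E_a$ for an average over $a$. A *unit price vector* is a vector $p\ge0$ with $\langle p,\mathbf 1\rangle=1$. All implied constants are absolute.

### 3.1 Markets and solution concepts

There are $n$ units of each of the $m$ goods. Buyer $a$ has budget $1$ and a continuous, concave, nondecreasing utility $u_a:\mathbb R^m_+\to\mathbb R_+$. We assume that $u_a(0)=0$ and that $u_a(x+r\mathbf 1)>u_a(x)$ for $r>0$. At prices $p\ge0$ a bundle $x$ costs $\langle p,x\rangle$, and
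$$\mathrm{opt}_a(p)=\sup\{u_a(x):\langle p,x\rangle\le1\}.$$
This Fisher market is also the Arrow–Debreu exchange economy in which every agent is endowed with $\mathbf 1$. We often use that $u_a(\theta x)\ge\theta u_a(x)$ for $\theta\in[0,1]$.

**Definition 3.1** ($\epsilon$-equilibrium). Prices $p$ and bundles $(x_a)$ form an *$\epsilon$-equilibrium* if:

1. $\langle p,x_a\rangle\le1$ for every $a$;
2. $u_a(x_a)\ge(1-\epsilon)\,\mathrm{opt}_a(p)$ for every $a$;
3. $\mathsf E_a x_{aj}\le1+\epsilon$ for every good $j$, and $\mathsf E_a x_{aj}\ge1-\epsilon$ whenever $p_j>0$.

In a *weak* $\epsilon$-equilibrium, up to $\epsilon n$ buyers are exempt from condition 2.

**Definition 3.2.** An *allocation* is a list of bundles with $\mathsf E_ax_a\le\mathbf 1$. A nonempty coalition $S$ *$\epsilon$-blocks* it if there are bundles $y_a$ with $\sum_{a\in S}y_a\le|S|\mathbf 1$ and $u_a(y_a)>(1+\epsilon)u_a(x_a)$ for all $a\in S$. The allocation is:

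- in the *$\epsilon$-core* if no coalition $\epsilon$-blocks it;
- *$\epsilon$-efficient* if the coalition of all buyers does not $\epsilon$-block it;
- *$\epsilon$-envy-free* if $u_a(x_a)\ge(1-\epsilon)u_a(x_b)$ for all $a,b$.

### 3.2 A simulation theorem

**Theorem 3.3** ([GPW17]). *There is $M=\mathsf{poly}(\ell)$ such that the following holds for every partial Boolean function $g$ on $\{0,1\}^\ell$. Let Alice hold $\alpha_1,\dots,\alpha_\ell\in\{0,1\}^M$ and let Bob hold $\beta_1,\dots,\beta_\ell\in[M]$. The randomized communication complexity of $g(\alpha_1(\beta_1),\dots,\alpha_\ell(\beta_\ell))$ is $\Theta(\log\ell)$ times the randomized query complexity of $g$.*

## 4 Proofs

Sections 4.1 and 4.2 provide the hard fixed point problem. Section 4.3 embeds it in a market. Sections 4.4 and 4.5 prove Theorems 2.1 and 2.2. The protocols of Theorem 2.3 are in Appendix B.

### 4.1 A hard end-of-line problem

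This step is a small variation on [BR16]. Let $N=2^k$ and
$$V=\{0,1\}^k\times\{0,1\}^k\times\{0,\dots,2k-1\}.$$
An ordering $\pi_0=0^k,\pi_1,\dots,\pi_{N-1}$ of $\{0,1\}^k$ defines a line in $V$ that starts at $(0^k,0^k,0)$. From $(\pi_t,\pi_t,0)$, overwrite the second string with $\pi_{t+1}$, one position per step. Then overwrite the first string in the same way. Each step increases the counter modulo $2k$. The line ends at $(\pi_{N-1},\pi_{N-1},0)$. The counter and one of the two strings determine $t$, so no vertex repeats.

The counter also determines which position a step may change. Hence four bits $I(v)$ specify whether $v$ is on the line, whether it is last, its successor, and its predecessor. Undefined bits are set to $0$.

**Lemma 4.1.** *Computing the first bit of $\pi_{N-1}$ requires $\Omega(N)$ randomized queries to $I$.*

*Proof.* Consider an oracle that returns the neighbors of a given string in the ordering. One call determines $I(a,b,r)$: ask about $a$ if $r\le k$, and about $b$ otherwise.

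Run a deterministic algorithm with at most $N/20$ calls on a uniformly random ordering. Until it asks about the last string, its answers divide the strings into known segments. The segments other than the initial one are in uniformly random order, and for large $N$ there are at least $0.89N$ of them. So the algorithm asks about the last string with probability at most $0.05/0.89$. If it does not, its output is correct with probability at most $0.5/0.89$. The sum is below $2/3$. $\square$

Apply Theorem 3.3 to the $4|V|$ bits of $I$, and let $\Lambda=[M]^4$. In the resulting problem $\mathsf{Line}_N$, Bob holds $\beta:V\to\Lambda$ and Alice holds $\alpha:V\times\Lambda\to\{0,1\}^4$. They are promised that $I(v)=\alpha(v,\beta(v))$ describes a line as above, and must find its end.

**Corollary 4.2.** *$\mathsf{Line}_N$ requires $\Omega(N)$ bits, and $|V\times\Lambda|\le N^{O(1)}$.*

### 4.2 Embedding the line as a Lipschitz function

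Call $f:[-1,1]^D\to[-1,1]^D$ *$L$-regular* if $\langle f(z),\mathbf 1\rangle=0$ and $|f_i(z)-f_i(z')|\le L\|z-z'\|$ for all $i,z,z'$.

**Proposition 4.3.** *There are constants $\rho_0,c_0>0$ such that for all $D\ge16$ and $\rho\le\rho_0$ there is $N=(1/\rho)^{\Theta(D)}$ with the following property. Every instance of $\mathsf{Line}_N$ defines an $O(1/\rho)$-regular function $f$ on $[-1,1]^D$ such that:*

1. *for a fixed partition of $[D]$, Alice knows $f_i$ for $i$ in one part, and Bob knows $f_i$ for $i$ in the other;*
2. *any $z$ with $\|f(z)-z\|\le c_0\rho^2$ reveals the end of the line without further communication.*

The proof is in Appendix A.

### 4.3 From the function to a market

#### 4.3.1 The market

Fix an $L$-regular function $f$ with $L\ge1$. Let $0<\eta\le1/(10L)$ and $\tau=\eta^2$. There are $D$ goods and $D$ *types* of buyers. Let $\mathbf e_i$ be $D$ times the $i$-th standard basis vector, so that $\langle p,\mathbf e_i\rangle=p_i$.

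**Plans.** A *plan* of type $i$ is a triple $(s,q,o)$ with
$$s\in[-2,2],\qquad q\in[-1,1]^D,\qquad o\in\{\mathbf e_i,\ 2\cdot\mathbf 1\}.$$
Think of $s$ as a guess of $p_i-1$ and of $q$ as a guess of $p-\mathbf 1$. The second option for $o$ protects the buyer when good $i$ is very expensive. Put $\varphi_i(q)=\frac14+\tau f_i(q)$. The plan consumes the bundle
$$B_i(s,q,o)=\mathbf 1+\varphi_i(q)\big(o-(1+s)\mathbf 1\big)+\tau\Big(\big(\langle q,\mathbf 1\rangle+\tfrac12\|q\|^2\big)\mathbf 1-q\Big)$$
and has value
$$w(s)=100-5s-s^2\in[86,106].$$
Every coordinate of $B_i$ is at least $1-3(\frac14+\tau)-2\tau\ge\frac15$. At a unit price vector $p$, the plan costs
$$\langle p,B_i\rangle=1+\varphi_i(q)\big(\langle p,o\rangle-1-s\big)+\tau\big(\tfrac12\|q\|^2-\langle q,p-\mathbf 1\rangle\big).\tag{1}$$

**Utilities.** A buyer may mix plans and consume leftover multiples of $\mathbf 1$:
$$u_i(x)=\sup\Big\{r+\sum_l\lambda_l\,w(s_l)\ :\ r\mathbf 1+\sum_l\lambda_lB_i(s_l,q_l,o_l)\le x\Big\}.$$
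The supremum is over $r\ge0$ and finite lists of plans with weights $\lambda_l\ge0$, $\sum_l\lambda_l\le1$.

The function $u_i$ is concave and nondecreasing, and it depends on $f$ only through $f_i$. Let $u_0(x)=\min_jx_j$. Then
$$u_0\le u_i\le u_0+106,\qquad u_i(x+r\mathbf 1)\ge u_i(x)+r\quad(r\ge0).\tag{2}$$
In particular, $\mathrm{opt}_i(p)\le107$ for every unit price vector $p$. Since $B_i\ge\frac15\mathbf 1$, we also have $u_i\le531u_0$. This gives $u_i(0)=0$ and continuity on the boundary of the orthant. Concavity gives continuity in the interior. So $u_i$ is a utility in the sense of Section 3.1.

#### 4.3.2 Analysis of the market

The next lemma is the heart of the reduction. If $\zeta$ is far from being a fixed point, we exhibit test prices at which the buyers' utility levels cost more than the whole supply.

**Lemma 4.4.** *Let $p$ be a unit price vector, and let $\zeta_i=\min\{p_i-1,1\}$. Suppose that bundles $x_1,\dots,x_D$ satisfy*
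$$\mathsf E_ix_i\le\mathbf 1\qquad\text{and}\qquad\mathsf E_i\big(\mathrm{opt}_i(p)-u_i(x_i)\big)_+\le\eta^4.$$
*Then $\|f(\zeta)-\zeta\|^2\le20L^2\eta$ and $\mathsf E_i|u_i(x_i)-w(\zeta_i)|=O(\eta^2)$.*

*Proof.* **An affordable plan.** Define
$$\sigma_i=\zeta_i-\frac{\tau\|\zeta\|^2}{2(\frac14+\tau)}\in[\zeta_i-2\tau,\ \zeta_i].$$
Consider the plan $(\sigma_i,\zeta,o)$ with the cheaper choice of $o$, for which $\langle p,o\rangle-1=\zeta_i$. Since $\langle\zeta,p-\mathbf 1\rangle\ge\|\zeta\|^2$, equation (1) bounds its cost by
$$1+(\tfrac14+\tau)(\zeta_i-\sigma_i)-\tfrac\tau2\|\zeta\|^2=1.$$
Hence $\mathrm{opt}_i(p)\ge w(\sigma_i)$. Writing $d_i=u_i(x_i)-w(\sigma_i)$, we obtain
$$\mathsf E_i(-d_i)_+\le\eta^4.\tag{3}$$

**Test prices.** Put
$$h=f(\zeta)-\zeta,\qquad y=\zeta+\eta h\in[-1,1]^D,\qquad\mu=-\langle\zeta,\mathbf 1\rangle\ge0.$$
Then $|h_i|\le2$ and $\langle h,\mathbf 1\rangle=\mu$. Therefore
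$$\hat p=\mathbf 1+y+(1-\eta)\mu\mathbf 1$$
is a unit price vector. For either choice of $o$ we have $\langle\hat p,o\rangle-1\ge y_i$. So by (1), every plan satisfies
$$\langle\hat p,B_i\rangle\ge1+\varphi_i(q)(y_i-s)+\tfrac\tau2\|q-y\|^2-\tfrac\tau2\|y\|^2-\tau\mu.\tag{4}$$

Split $y_i-s=(\sigma_i-s)+(\zeta_i-\sigma_i)+\eta h_i$. We bound the three parts in turn.

For the first, let $\kappa_i=1/(4(5+2\sigma_i))\in[\frac1{28},1]$. Since $w$ is quadratic,
$$\tfrac14(\sigma_i-s)=\kappa_i\big(w(s)-w(\sigma_i)\big)+\kappa_i(s-\sigma_i)^2.$$
Also $\kappa_it^2-\tau|t|\ge-7\tau^2$ for all $t$. Hence
$$\varphi_i(q)(\sigma_i-s)\ge\kappa_i\big(w(s)-w(\sigma_i)\big)-7\tau^2.$$
For the second, the definition of $\sigma_i$ gives
$$\varphi_i(q)(\zeta_i-\sigma_i)\ge\frac{1-4\tau}{1+4\tau}\cdot\frac\tau2\|\zeta\|^2\ge\frac\tau2\|\zeta\|^2-4\tau^2.$$
For the third, $|f_i(q)-f_i(\zeta)|\le L(\|q-y\|+2\eta)$, so
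$$\varphi_i(q)\,\eta h_i\ge\tfrac\eta4h_i+\tau\eta h_if_i(\zeta)-2\tau\eta L\|q-y\|-4L\tau\eta^2.$$

Substitute these bounds into (4), and use
$$\tfrac\tau2\|q-y\|^2-2\tau\eta L\|q-y\|\ge-2L^2\tau\eta^2,\qquad\tfrac\tau2\big(\|\zeta\|^2-\|y\|^2\big)\ge-\tau\eta\langle\zeta,h\rangle-2\tau\eta^2.$$
Since $\tau=\eta^2$ and $L\ge1$, every plan satisfies
$$\langle\hat p,B_i\rangle\ge A_i+\kappa_i\big(w(s)-w(\sigma_i)\big),\tag{5}$$
where
$$A_i=1+\tfrac\eta4h_i-\eta^2\mu+\eta^3\big(h_if_i(\zeta)-\langle\zeta,h\rangle\big)-19L^2\eta^4.$$

**Averaging over buyers.** Note that $A_i\le2\le\kappa_iw(\sigma_i)$ and $\kappa_i\le1$. So by (5), any mixture of plans and leftover $r$ that fits inside $x_i$ satisfies
$$\langle\hat p,x_i\rangle\ge A_i-\kappa_iw(\sigma_i)+\kappa_i\Big(r+\sum_l\lambda_lw(s_l)\Big).$$
Taking the supremum gives $\langle\hat p,x_i\rangle\ge A_i+\kappa_id_i$. Now $\mathsf E_i\langle\hat p,x_i\rangle\le1$, while
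$$\mathsf E_iA_i=1+(\tfrac\eta4-\eta^2)\mu+\eta^3\|h\|^2-19L^2\eta^4.$$
The term with $\mu$ is nonnegative. Together with (3), this yields
$$\eta^3\|h\|^2+\tfrac1{28}\mathsf E_i(d_i)_+\le20L^2\eta^4.$$
The first claim follows, and so does $\mathsf E_i|d_i|=O(L^2\eta^4)=O(\eta^2)$. The second claim holds because $|w(\sigma_i)-w(\zeta_i)|=O(\eta^2)$. $\square$

We now allow larger markets. They contain the same number $R\ge1$ of *main* buyers of each type $i\in[D]$, and possibly other buyers. Goods beyond the first $D$ are worthless to everyone, and we drop them from all bundles.

Call the main buyers' bundles *$\xi$-supported* if, for some unit price vector $p\in\mathbb R^D$,
$$\mathsf E_ax_a\le(1+\xi)\mathbf 1\qquad\text{and}\qquad\mathsf E_a\big(\mathrm{opt}_a(p)-u_a(x_a)\big)_+\le\xi,$$
where both averages are over the main buyers.

**Corollary 4.5.** *Let $D\ge16$ and let $\xi$ be below a suitable absolute constant. Set $\rho=(108\xi)^{1/28}$ and $\eta=\rho^7$. Build the types from Proposition 4.3, and give type $i$ to the party that knows $f_i$. Then finding $\xi$-supported bundles requires $(1/\xi)^{\Omega(D)}$ bits.*

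*Proof.* Let $x_i$ be the average bundle of the main buyers of type $i$, divided by $1+\xi$. By concavity and $\mathrm{opt}_i\le107$, these bundles satisfy the hypotheses of Lemma 4.4, since $108\xi=\eta^4$. As $L=O(1/\rho)$, the lemma gives $\|f(\zeta)-\zeta\|=O(\rho^{5/2})$.

The parties announce the numbers $\min\{u_i(x_i),106\}$ to precision $\eta^2$, using $O(D\log(1/\rho))$ bits. Let $\zeta'_i\in[-1,1]$ be the point at which $w$ is closest to the $i$-th number. Since $|w'|\ge3$ on $[-1,1]$, the lemma gives $\mathsf E_i|\zeta_i'-\zeta_i|=O(\eta^2)$, and hence $\|\zeta'-\zeta\|=O(\eta)$. Thus
$$\|f(\zeta')-\zeta'\|=O(\rho^{5/2}+L\eta)\le c_0\rho^2.$$
The parties have solved $\mathsf{Line}_N$ with only $O(\log N)$ additional bits. Corollary 4.2 completes the proof. $\square$

### 4.4 Competitive equilibrium

*Proof of Theorem 2.1.* Let $D=\min\{n,m\}$ and $R=\lfloor n/D\rfloor$, so that $RD\ge n/2$. Use the types of Corollary 4.5 with $\xi=428\epsilon$. The other $n-RD$ buyers have utility $u_0$.

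Consider a weak $\epsilon$-equilibrium. By conditions 1 and 3, one unit of every good costs at most $1/(1-\epsilon)$ in total. The first $D$ prices are not all zero, since otherwise every $\mathrm{opt}_a$ would be infinite. Rescale these $D$ prices to a unit price vector $p$. If $y$ is affordable at $p$, then $(1-\epsilon)y$ is affordable at the original prices. So every non-exempt buyer has
$$u_a(x_a)\ge(1-2\epsilon)\,\mathrm{opt}_a(p).$$

At most a $2\epsilon$ fraction of the main buyers are exempt. The main buyers' average shortfall is therefore at most $107\cdot4\epsilon=\xi$. Each non-exempt buyer with utility $u_0$ holds at least $(1-2\epsilon)\mathbf 1$. So the amount of any good held by the main buyers is at most
$$(1+\epsilon)n-(1-2\epsilon)(n-RD-\epsilon n)\le RD+4\epsilon n\le(1+8\epsilon)RD.$$
Their bundles are thus $\xi$-supported, and Corollary 4.5 applies. $\square$

### 4.5 The core and fair division

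#### 4.5.1 The market

Let $H$ be a large integer constant. Set $\epsilon=H^{-3}$, $R=H^2$ and $D=\lfloor n/(R+H)\rfloor$. We may assume $D\ge H$.

For each type $i$ there are $R$ main buyers and a *chain* of $H$ further buyers, with utilities
$$u_0+\tfrac\ell H(u_i-u_0),\qquad\ell=0,\dots,H-1.$$
All of them belong to the party that knows $f_i$. The remaining buyers have utility $u_0$. Every utility in this market satisfies (2).

The main buyers form a $1-O(1/H)$ fraction of the population. So in any allocation their average bundle is at most $(1+O(1/H))\mathbf 1$.

#### 4.5.2 Analysis of the market

Fix an allocation and write $t_a=u_a(x_a)$. In this subsection, averages are over all $n$ buyers. Let
$$Y_a=\{y\ge0:u_a(y)>(1+\epsilon)t_a\}.$$
This set is nonempty, convex and upward closed. Given a unit price vector $p$, let $c_a=\inf_{y\in Y_a}\langle p,y\rangle$.

**Lemma 4.6.** *If the allocation is in the $\epsilon$-core, then $\mathsf E_a(1-c_a)_+\le2/H^2$ for some unit price vector $p$.*

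*Proof.* Consider the convex set
$$Z=\Big\{\sum_a\lambda_a(y_a-\mathbf 1)\ :\ \lambda_a\in[0,1],\ y_a\in Y_a\Big\}.$$
Suppose that it contains a point that is at most $-2D\mathbf 1$. Fix the corresponding bundles $y_a$, and take a vertex of the polytope
$$\Big\{\lambda\in[0,1]^n:\sum_a\lambda_a(y_a-\mathbf 1)\le-2D\mathbf 1\Big\}.$$
At most $D$ of its coordinates are fractional. Dropping one of them raises the sum by at most $\mathbf 1$. So $S=\{a:\lambda_a=1\}$ satisfies $\sum_{a\in S}(y_a-\mathbf 1)\le-D\mathbf 1$. Then $S$ is nonempty and $\epsilon$-blocks the allocation, a contradiction.

We can therefore separate $Z$ from $\{z:z\le-2D\mathbf 1\}$. This gives a unit price vector with $\langle p,z\rangle\ge-2D$ on $Z$. Hence $\sum_a(1-c_a)_+\le2D\le2n/H^2$. $\square$

**Lemma 4.7.** *If the allocation is $\epsilon$-envy-free and $\epsilon$-efficient, then $\mathsf E_a(1-c_a)_+=O(1/H)$ for some unit price vector $p$.*

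*Proof.* Some buyer holds at most one unit of the first good, and so has utility at most $107$. Her envy constraints and (2) give $u_0(x_b)=O(1)$ for every $b$. Hence $u_a(x_b)=O(1)$ for all $a,b$, and envy-freeness implies
$$t_a-u_a(x_b)\ge-O(\epsilon).\tag{6}$$

By efficiency, $\mathbf 1$ lies outside the convex, upward closed set $\frac1n\sum_aY_a$. Separation gives a unit price vector $p$ with $\mathsf E_ac_a\ge1$. By (2), we can move any bundle $y$ into $Y_a$ by adding a multiple of $\mathbf 1$, which shows that
$$c_a\le\langle p,y\rangle+\big(t_a-u_a(y)\big)_++O(\epsilon).\tag{7}$$
In particular $c_a\le\langle p,x_a\rangle+O(\epsilon)$. Since $\mathsf E_a\langle p,x_a\rangle\le1\le\mathsf E_ac_a$, the numbers $\omega_a=|\langle p,x_a\rangle-c_a|$ have average $O(\epsilon)$.

Extend chain $i$ by any one main buyer of type $i$, and let $g=u_i-u_0$, which takes values in $[0,106]$. Consecutive buyers $a,b$ on the extended chain have $u_b=u_a+g/H$. Therefore
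$$\big(t_a-u_a(x_b)\big)+\big(t_b-u_b(x_a)\big)=\frac{g(x_b)-g(x_a)}H=:\Delta_{ab}.$$
By (6), the positive part of each summand is at most $\Delta_{ab}+O(\epsilon)$. Applying (7) in both directions gives
$$|c_a-c_b|\le\omega_a+\omega_b+\Delta_{ab}+O(\epsilon).$$
Along the chain, the terms $\Delta_{ab}$ telescope to at most $106/H$.

A buyer with utility $u_0$ has $c_a=(1+\epsilon)t_a$. By (6), these values all lie within $O(\epsilon)$ of a single number $c^*$. Every chain starts with such a buyer. Let $\Omega_i$ be the sum of $\omega$ over the $H$ buyers of chain $i$. Then every chain buyer or main buyer $a$ of type $i$ satisfies
$$|c_a-c^*|\le2\Omega_i+\omega_a+O(1/H).$$
Averaging,
$$\mathsf E_a|c_a-c^*|\le\big(2(R+H)+1\big)\mathsf E_a\omega_a+O(1/H)=O(1/H).$$
Since $\mathsf E_ac_a\ge1$, we get $c^*\ge1-O(1/H)$, and the lemma follows. $\square$

*Proof of Theorem 2.2.* Take $p$ from Lemma 4.6 or Lemma 4.7. If $y$ is affordable and $0\le\theta<\min\{1,c_a\}$, then $\theta y\notin Y_a$, so $\theta u_a(y)\le(1+\epsilon)t_a$. Since $\mathrm{opt}_a(p)\le107$, it follows that
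$$\big(\mathrm{opt}_a(p)-t_a\big)_+\le107\big((1-c_a)_++\epsilon\big).$$
So the main buyers' bundles are $(C/H)$-supported. Here $C$ is an absolute constant, because the analysis used only (2) and the assumptions of Section 3.1. Choose $H$ large and apply Corollary 4.5 with $\xi=C/H$. Since $D=\Omega(n)$, the theorem follows. $\square$

## 5 An Open Problem: The Approximation Threshold

Our constants are small. On the other side, maximizing Nash welfare is a convex program, and for a broad family of concave utilities it yields prices at which every buyer gets half of her optimal utility [GTV25]. For public goods, a factor $e/(e-1)$ was recently obtained for the core [PV26]. What is the smallest $\epsilon$ for which an $\epsilon$-equilibrium can be found with polynomial communication?

## A Proof of Proposition 4.8's market counterpart: Proposition 4.3

For a finite set $W$, let
$$K(W)=\{\lambda\in\mathbb R_+^W:|\mathrm{supp}\,\lambda|\le2,\ |\lambda|_1\le1\},$$
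with the $\ell_1$ metric. We identify elements of $W$ with basis vectors. A *face* is a subset $K(U)$ with $U\subseteq W$ and $|U|\le2$.

We use the following **gluing principle**: a map defined on a union of faces, and $C$-Lipschitz on each of them, is $C$-Lipschitz. Indeed, the coordinatewise minimum $\nu$ of $\lambda$ and $\lambda'$ lies in every face that contains either one, and $|\lambda-\nu|_1+|\nu-\lambda'|_1=|\lambda-\lambda'|_1$.

### A.1 A local function on sparse vectors

**Lemma A.1.** *For every line $v_0,\dots,v_T$ of Section 4.1 there is an $O(1)$-Lipschitz map $F:K(V)\to K(V)$ such that:*

1. *$F(\lambda)$ is determined by $\lambda$ and the values $I(v)$ for $v\in\mathrm{supp}\,\lambda$;*
2. *if $|F(\lambda)-\lambda|_1\le0.01$, then $\lambda_{v_T}>0.9$.*

*Proof.* For $\theta\in[0,T]$ let $\gamma(\theta)=\sum_t(1-|\theta-t|)_+\,v_t$. Comparing the coefficients gives
$$\min\{|\theta-\theta'|,2\}\le|\gamma(\theta)-\gamma(\theta')|_1\le2|\theta-\theta'|.$$
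Let $\Gamma=\{r\gamma(\theta):r\in[0,1],\ \theta\in[0,T]\}$, which is a union of faces. Take $\nu=r\gamma(\theta)$ with $r\ge\frac12$, and $\nu'=r'\gamma(\theta')$. Since $r|\gamma(\theta)-\gamma(\theta')|_1\le|\nu-\nu'|_1+|r-r'|$, we have
$$|r-r'|\le|\nu-\nu'|_1,\qquad\min\{|\theta-\theta'|,2\}\le4|\nu-\nu'|_1.\tag{8}$$

**The map.** First define a retraction $\Pi:K(V)\to\Gamma$. On a face spanned by two consecutive vertices of the line, $\Pi$ is the identity. On the face of any other pair $u,v$, send $au+bv$ to $(a-b)_+u+(b-a)_+v$, and then delete the coordinates that are off the line. These rules agree where faces meet, and by gluing $\Pi$ is $1$-Lipschitz. Also $\Pi(\lambda)\le\lambda$.

Next define $G:\Gamma\to\Gamma$. Let $\omega=(1-\theta)_+$ be the weight of $v_0$ in $\gamma(\theta)$, and set
$$G(r\gamma(\theta))=\begin{cases}(1-2r+2r\omega)\,v_0,&r\le\frac12,\\ r'\gamma(\theta'),&r\ge\frac12.\end{cases}$$
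Here $r'=\min\{1,\ \omega+4r-2\}$, and $\theta'$ is $\theta+\max\{-1,\ 8r-7\}$ truncated to $[0,T]$. At $r=\frac12$ both cases give $\omega v_0$.

The first case is an affine function of the point $r\gamma(\theta)$. The second is $O(1)$-Lipschitz within each face, by (8). So $G$ is $O(1)$-Lipschitz, and so is $F=G\circ\Pi$.

**Locality.** The values of $I$ on the support of $\lambda$ determine $\Pi(\lambda)$. They also identify the neighbors of these vertices on the line, and whether the line ends there. This determines $G(\Pi(\lambda))$, because $|\theta'-\theta|\le1$ and $v_0$ is public.

**Fixed points.** Let $c=0.01$, suppose that $|F(\lambda)-\lambda|_1\le c$, and write $\nu=\Pi(\lambda)=r\gamma(\theta)$. Applying $\Pi$ gives $|G(\nu)-\nu|_1\le c$. When $r\ge\frac12$, (8) gives $|r-r'|\le c$ and $|\theta-\theta'|\le4c$.

- If $r\le\frac12$, the mass $r(1-\omega)$ of $\nu$ outside $v_0$ is at most $c$. Then $|G(\nu)|_1\ge1-2c>r+c$, which is impossible.
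- If $\frac12<r\le\frac34$, then $\theta'=(\theta-1)_+$, so $\theta\le4c$. Then $r'\ge\omega\ge1-4c>r+c$, which is impossible.
- If $r>\frac34$, then $r'=1$, so $r\ge1-c$ and $8r-7>4c$. This forces $T-\theta\le4c$.

Hence $\lambda_{v_T}\ge\nu_{v_T}\ge(1-c)(1-4c)>0.9$. $\square$

### A.2 Encoding sparse vectors in few dimensions

**Lemma A.2.** *Let $d\ge4$, let $\rho$ be below a suitable absolute constant, and let $4\le|W|\le\rho^{-d/40}$. There are maps $E:K(W)\to[-1,1]^d$ and $\mathrm{Dec}:\mathbb R^d\to K(W)$ such that each coordinate of $E$ is $1$-Lipschitz, $\mathrm{Dec}$ is $O(1/\rho)$-Lipschitz, and $\mathrm{Dec}\circ E$ is the identity.*

*Proof.* Choose independent uniform points $b_v\in[-1,1]^d$ for $v\in W$, and let $E(\lambda)=\sum_v\lambda_vb_v$.

The unit ball of the span of three points is covered by $(3/\rho)^3$ balls of radius $\rho$. A ball of normalized radius $2\rho$ has probability at most $(\sqrt{2\pi e}\,\rho)^d\le(5\rho)^d$. So the probability that some $b_v$ lies within distance $\rho$ of the span of three others is at most
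$$|W|^4(3/\rho)^3(5\rho)^d\le27\cdot5^d\rho^{0.15d}<1.$$
Fix points for which this does not happen. A difference of two elements of $K(W)$ has at most four nonzero entries, so $|\lambda_v-\lambda'_v|\le\|E(\lambda)-E(\lambda')\|/\rho$ for every $v$. Therefore
$$g_v(x)=\max_{\lambda\in K(W)}\big(\lambda_v-\|x-E(\lambda)\|/\rho\big)$$
is $(1/\rho)$-Lipschitz and satisfies $g_v(E(\lambda))=\lambda_v$.

Let $t(x)$ be the positive part of the third largest of the numbers $g_v(x)$, and put $\nu_v=(g_v(x)-t(x))_+$. The vector $\nu$ has at most two nonzero entries, and each entry is $(2/\rho)$-Lipschitz in $x$. So $\nu$ is $(8/\rho)$-Lipschitz in $\ell_1$. Take $\mathrm{Dec}(x)=\nu/\max\{1,|\nu|_1\}$. $\square$

### A.3 The function $f$

Let $d=\lfloor D/4\rfloor$ and $W=V\times\Lambda$. Take the largest power of two $N$ for which $|W|\le\rho^{-d/40}$. By Corollary 4.2, $N=(1/\rho)^{\Theta(D)}$. Fix $E$ and $\mathrm{Dec}$ from Lemma A.2. We regard $V$ as a subset of $W$ by attaching one fixed label.

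**Bob's function.** Let $J_\beta:K(V)\to K(W)$ be the isometry that moves the weight of each $v$ to $(v,\beta(v))$. Set $f_B=E\circ J_\beta\circ\mathrm{Dec}$.

**Alice's function.** Alice considers every $\beta'$ for which $(\alpha,\beta')$ satisfies the promise. Let $F_{\beta'}$ be the map of Lemma A.1 for the resulting line. She defines
$$\Phi(J_{\beta'}\lambda)=F_{\beta'}(\lambda).$$
This is well defined by locality: the point $J_{\beta'}\lambda$ determines $\lambda$ and the labels on its support, and hence the values of $I$ there. The domain of $\Phi$ is a union of faces, and by gluing $\Phi$ is $O(1)$-Lipschitz.

Each coordinate of the map $E(\nu)\mapsto E(\Phi(\nu))$ is therefore $O(1/\rho)$-Lipschitz. A real Lipschitz function on a subset of a metric space extends to the whole space with the same constant [McS34]. Extend each coordinate to $\mathbb R^d$ and truncate it to $[-1,1]$. Call the result $f_A$.

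**Combining them.** Write $z=(x,x',y,y',z'')$, where the first four blocks have length $d$, and let
$$f(z)=\big(f_A(y),\,-f_A(y),\,f_B(x),\,-f_B(x),\,0\big).$$
Since $D\le5d$, the normalized norm of a block is at most three times that of the whole vector. So $f$ is $O(1/\rho)$-regular, and property 1 holds.

Suppose that $\|f(z)-z\|\le\delta$, and let $\lambda=\mathrm{Dec}(x)$. Then
$$\|y-E(J_\beta\lambda)\|\le3\delta\qquad\text{and}\qquad\|x-f_A(y)\|\le3\delta.$$
Since $f_A(E(J_\beta\lambda))=E(F_\beta(\lambda))$, we get $\|x-E(F_\beta(\lambda))\|=O(\delta/\rho)$. Applying $\mathrm{Dec}$ gives
$$|\lambda-F_\beta(\lambda)|_1=O(\delta/\rho^2).$$
For $\delta=c_0\rho^2$ with $c_0$ small, this is at most $0.01$. By Lemma A.1, the end of the line is the vertex of largest weight in $\mathrm{Dec}(x)$. The decoder is public, so property 2 holds.

In this argument $x$ must be decoded into $K(V)$. Accordingly, in the definitions of $f_B$ and $\lambda$, $\mathrm{Dec}$ is followed by deleting the coordinates outside $V$. This deletion is $1$-Lipschitz and fixes $K(V)$. $\square$

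## B Proof of Theorem 2.3

We use the Arrow–Debreu theorem [AD54] in the following form. Suppose that traders have strictly positive endowments and utilities as in Section 3.1. Then there is a unit price vector at which they have optimal bundles whose sum is at most the total endowment.

Let $\epsilon\le1/16$. It suffices to find $p$ and $(x_a)$ with
$$\langle p,\mathbf 1\rangle\le1+2\epsilon,\quad\langle p,x_a\rangle\le1+4\epsilon,\quad\mathsf E_ax_a\le(1+2\epsilon)\mathbf 1,\quad u_a(x_a)\ge(1-2\epsilon)\mathrm{opt}_a(p).\tag{9}$$
Indeed, divide the bundles by $1+2\epsilon$. Hand out the unsold goods in proportion to the unspent parts of budgets $1+4\epsilon$, which together cover their value. Then divide the prices by $1+4\epsilon$. The result is an $8\epsilon$-equilibrium.

**Few goods.** For the analysis, add a trader with endowment $\epsilon n\mathbf 1$ and utility $(\prod_jx_j)^{1/m}$. Take an equilibrium $(p^*,x^*)$. The added trader buys $\epsilon n/p_j^*$ units of good $j$, so $p^*\ge\frac\epsilon2\mathbf 1$. Hence $\langle x_a^*,\mathbf 1\rangle\le2/\epsilon$ for every original buyer.

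Round $p^*$ up to multiples of $\epsilon^2$, and each $x_a^*$ up to multiples of $\epsilon$. The result satisfies (9). Each rounded vector is described by $m$ nonnegative integers with sum at most $3m/\epsilon^2$, so it has $(1/\epsilon)^{O(m)}$ possible values. Each buyer announces, for every candidate pair $(p,x_a)$, whether her utility condition in (9) holds. The buyers then select the first combination that satisfies (9).

**Few buyers.** We guess the utility levels, as in [GTV22]. Normalize $u_a(\mathbf 1)=1$, and put $\tilde u_a(x)=u_a(x)+\epsilon\min_jx_j$ and $\kappa=\epsilon/n$. For each $t\in[1,3n]^n$ whose entries are multiples of $\epsilon\kappa$, consider two convex systems:

- **(P)** $p\ge0$, $\ 1\le\langle p,\mathbf 1\rangle\le1+\kappa$, and $\langle p,y\rangle\ge1$ whenever $\tilde u_a(y)\ge t_a$ for some $a$.
- **(X)** $x_a\ge0$ and $\tilde u_a(x_a)\ge t_a$ for all $a$, and $\mathsf E_ax_a\le(1+2\kappa)\mathbf 1$.

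Solutions of both systems for the same $t$ satisfy (9). Each bundle costs at least $1$ and the average cost is at most $1+4\kappa$, so each costs at most $1+4\epsilon$. Hence $\min_jx_{aj}\le2$ and $u_a(x_a)\ge t_a-2\epsilon\ge(1-2\epsilon)t_a$. Finally, (P) implies $\mathrm{opt}_a(p)\le t_a$.

Let $(p^*,x^*)$ be an equilibrium for the utilities $\tilde u_a$. Its utility levels lie in $[1,2n]$. If $t$ is obtained by rounding them up, then (P) contains $p^*+[0,\kappa]^m$ and (X) contains $x^*+[\kappa,2\kappa]^{nm}$. So each system contains an ordinary Euclidean ball of radius $r=\kappa/2$, centered within a known distance $Q=\mathsf{poly}(n,m)$ of the origin.

A solution is then found by the perceptron method, started at the origin. While the current point violates some buyer's constraint, she announces a unit normal of a separating hyperplane, pointing toward her feasible set. She rounds it to within $r/(4Q)$ without increasing its length. Public constraints are assigned to the first buyer. The point moves by $r$ times the announced vector, which lowers its squared distance to the center by at least $r^2/2$.

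So $2Q^2/r^2$ steps suffice for the right $t$, and we abandon any $t$ that takes longer. Each $t$ costs $\mathsf{poly}(n,m,1/\epsilon)$ bits, and there are $(n/\epsilon)^{O(n)}$ choices of $t$. $\square$

## References

- [AD54] K. Arrow, G. Debreu. Existence of an equilibrium for a competitive economy. *Econometrica*, 1954.
- [And78] R. Anderson. An elementary core equivalence theorem. *Econometrica*, 1978.
- [BR16] Y. Babichenko, A. Rubinstein. Communication complexity of approximate Nash equilibria. arXiv, 2016; STOC 2017.
- [CT09] X. Chen, S.-H. Teng. Spending is not easier than trading. ISAAC 2009.
- [CT19] R. Cole, Y. Tao. On the existence of Pareto efficient and envy free allocations. arXiv:1906.07257.
- [Deb74] G. Debreu. Excess demand functions. *J. Math. Econ.*, 1974.
- [DFHM24] A. Deligkas, J. Fearnley, A. Hollender, T. Melissourgos. Constant inapproximability for Fisher markets. EC 2024.
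- [DFHM26] A. Deligkas, J. Fearnley, A. Hollender, T. Melissourgos. Fisher markets with approximately optimal bundles and the need for a PCP theorem for PPAD. arXiv:2604.27276.
- [DPS03] X. Deng, C. Papadimitriou, S. Safra. On the complexity of price equilibria. *JCSS*, 2003.
- [DS63] G. Debreu, H. Scarf. A limit theorem on the core of an economy. *Int. Econ. Rev.*, 1963.
- [GKP19] A. Ganor, Karthik C. S., D. Pálvölgyi. On communication complexity of fixed point computation. arXiv:1909.10958.
- [GPW17] M. Göös, T. Pitassi, T. Watson. Query-to-communication lifting for BPP. FOCS 2017.
- [GTV22] J. Garg, Y. Tao, L. Végh. Approximating equilibrium under constrained piecewise linear concave utilities with applications to matching markets. SODA 2022.
- [GTV25] J. Garg, Y. Tao, L. Végh. Approximating competitive equilibrium by Nash welfare. SODA 2025.
- [Hay45] F. Hayek. The use of knowledge in society. *Amer. Econ. Rev.*, 1945.
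- [HPV89] M. Hirsch, C. Papadimitriou, S. Vavasis. Exponential lower bounds for finding Brouwer fixed points. *J. Complexity*, 1989.
- [Hur77] L. Hurwicz. On the dimensional requirements of informationally decentralized Pareto-satisfactory processes. In *Studies in Resource Allocation Processes*, 1977.
- [McS34] E. McShane. Extension of range of functions. *Bull. AMS*, 1934.
- [MR74] K. Mount, S. Reiter. The informational size of message spaces. *J. Econ. Theory*, 1974.
- [NS06] N. Nisan, I. Segal. The communication requirements of efficient allocations and supporting prices. *J. Econ. Theory*, 2006.
- [PV26] S. Pyne, P. Verma. Approximating the core: algorithms, hardness, and applications to pluralistic alignment. arXiv:2612.10875.
- [PY10] C. Papadimitriou, M. Yannakakis. An impossibility theorem for price-adjustment mechanisms. *PNAS*, 2010.
- [Rub16] A. Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. FOCS 2016.
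- [RW16] T. Roughgarden, O. Weinstein. On the communication complexity of approximate fixed points. FOCS 2016.
- [Sca60] H. Scarf. Some examples of global instability of the competitive equilibrium. *Int. Econ. Rev.*, 1960.
- [Seg06] I. Segal. Communication in economic mechanisms. In *Advances in Economics and Econometrics*, 2006.
- [SS78] D. Saari, C. Simon. Effective price mechanisms. *Econometrica*, 1978.
- [TV24] T. Tröbst, V. Vazirani. Cardinal-utility matching markets: the quest for envy-freeness, Pareto-optimality, and efficient computability. EC 2024.
- [VY11] V. Vazirani, M. Yannakakis. Market equilibrium under separable, piecewise-linear, concave utilities. *J. ACM*, 2011.
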